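\documentclass[reqno,letterpaper,11pt]{amsart}
\usepackage[margin=1.25in,footskip=0.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title{A short proof of the deformed single ring theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $A=A_N$ and $\Sigma=\Sigma_N\geq 0$ be uniformly bounded deterministic matrices that converge in $\ast$-distribution to operators $a$ and $\sigma\neq0$, and let $U$, $V$ be independent Haar unitary matrices. We give a short proof that the eigenvalue distribution of $U\Sigma V^*+A$ converges in probability to the Brown measure of $T+a$, where $T$ is $R$-diagonal, free from $a$, and $|T|$ is distributed as $\sigma$. Ho and Zhong proved this for Hermitian or unitary $A$, and for general $A$ under invertibility and regularity hypotheses. We need none of these hypotheses. Beyond asymptotic freeness, the proof rests on Jensen's formula, Weyl's inequality and the mean log-determinant of a Gaussian matrix. It uses no least singular value estimate, local law or subordination function.
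\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Eigenvalues of a sum of two matrices}
Voiculescu's asymptotic freeness theorem \cite{Voi} computes the limiting $\ast$-moments of a sum of two large matrices in generic position. For Hermitian matrices, this determines the limiting eigenvalue distribution. For non-normal matrices it only provides a candidate, the Brown measure \cite{Brown} of the limiting operator. The candidate can be wrong, because a few tiny singular values can dominate a determinant without affecting the limit of any moment.

A basic non-normal example is $U\Sigma V^*$, where $U$ and $V$ are independent Haar unitary matrices and $\Sigma\geq0$ is deterministic. Its limit is an $R$-diagonal operator in the sense of Nica and Speicher \cite{NS}, whose Brown measure was found by Haagerup and Larsen \cite{HL}. Feinberg and Zee \cite{FZ} predicted that the eigenvalues fill a single ring. Guionnet, Krishnapur and Zeitouni \cite{GKZ} proved this under a hypothesis on the least singular value and a regularity hypothesis on $\Sigma$. The first was removed by Rudelson and Vershynin \cite{RV}, and the second was weakened by Basak and Dembo \cite{BD}. Local versions are due to Benaych-Georges \cite{BG} and to Bao, Erd\H{o}s and Schnelli \cite{BES}.

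Ho and Zhong \cite{HZ} extended the theorem to $U\Sigma V^*+A$ with $A$ deterministic. Their proof divides the plane according to the description of the Brown measure by Bercovici and Zhong \cite{BZ}. It applies the local law of \cite{BES} in the bulk, the approximate subordination functions of \cite{BG} outside it, and the least singular value estimate of \cite{RV} in both regions.

In this article we replace all of these tools by one elementary inequality for the expected log-determinant. The resulting proof treats all points of the plane alike and needs no formula for the limit.

\subsection{The model and the main result}
We work under the standing assumptions of \cite{HZ}. All matrices are $N\times N$, the index $N$ is usually suppressed, and $\tr$ is the normalized trace.
\begin{enumerate}
\item The matrices $U$ and $V$ are independent and Haar-distributed on the unitary group.
\item The matrix $\Sigma$ is deterministic, diagonal and nonnegative, and its eigenvalue distribution has a weak limit $\mu_\sigma\neq\delta_0$.
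\item The matrix $A$ is deterministic, and each of its $\ast$-moments has a limit.
\item We have $\|A\|,\|\Sigma\|\leq M$ for a constant $M$ that does not depend on $N$.
\end{enumerate}
Let $\mathcal A$ be a von Neumann algebra with a faithful normal tracial state $\tau$. Let $a\in\mathcal A$ have the limiting $\ast$-moments of $A$, and let $T\in\mathcal A$ be an $R$-diagonal operator, $\ast$-free from $a$, such that $|T|$ has law $\mu_\sigma$. Put
\begin{equation}\label{eq:model}
Y=U\Sigma V^*+A,\qquad y=T+a.
\end{equation}

\begin{definition}[\cite{Brown}; see also {\cite[Chapter 11]{MS}}]
The \emph{logarithmic potential} of $x\in\mathcal A$ is the locally integrable subharmonic function $h_x(\lambda)=\tau[\log|x-\lambda|]$ on $\C$. The \emph{Brown measure} of $x$ is the distributional Laplacian $\mu_x=\frac1{2\pi}\Delta h_x$. It is a probability measure supported in the spectrum of $x$.
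\end{definition}

For a matrix $X$ with eigenvalues $z_1,\dots,z_N$, the same definition with $\tr$ in place of $\tau$ gives
\begin{equation}\label{eq:matrixpotential}
h_X(\lambda)=\frac1N\log|\det(X-\lambda)|=\frac1N\sum_{j=1}^N\log|z_j-\lambda|,
\end{equation}
so $\mu_X$ is the empirical eigenvalue distribution. Our main result, proved in Section~\ref{sect:main}, is the following.

\begin{theorem}\label{thm:main}
Under assumptions \textup{(1)--(4)}, the empirical eigenvalue distribution of $Y$ converges weakly in probability to the Brown measure of $y$.
\end{theorem}

This contains both main theorems of \cite{HZ}, which reach the same conclusion under additional hypotheses. In \cite[Theorem 1.2]{HZ}, $A$ is Hermitian or unitary. In \cite[Theorem 1.3]{HZ}, one assumes $\|\Sigma^{-1}\|\leq N^\alpha$, together with a bound down to a scale $N^{-\kappa}$ on the Cauchy transform of the symmetrized singular value distribution of $\Sigma$ or of $A-\lambda$. The case $A=0$ is the single ring theorem.

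\begin{remark}[The method and its sources]
We take the part of $U\Sigma V^*$ that carries the $k$ largest singular values and rotate it independently of the rest. This at most doubles $k$ singular values and increases none of the others. By Jensen's formula, the expected log-determinant therefore rises by at most $k\log 2$. But the rotated part is now an independent noise of rank $k$, and such a noise removes the $k$ smallest singular values from the determinant at a cost of order $k\log(N/k)$. Taking $k\approx\varepsilon N$ gives the uniform integrability of the logarithm that Girko's Hermitization requires.

Several ingredients have precedents. Hermitization is surveyed in \cite{BC}, and the $L^2$ bound on potentials that we use appears in the replacement principle of Tao and Vu \cite{TV}. Regularization by independent noise goes back to \'Sniady \cite{Sniady}. Applying Jensen's formula one variable at a time is the classical way to estimate a Mahler measure \cite{Mahler}; see \cite{Rivin} for related inequalities for averages over the unitary group.

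Two recent works are closest in spirit. Sah, Sahasrabudhe and Sawhney \cite{SSS} prove the sparse circular law by comparing the determinant with a truncated product of singular values of a minor. Collins, Kitagawa, Miyagawa, Yuan and Zhong \cite{CKMYZ} use invariance and subharmonicity to compare polynomials in GUE matrices with a noisy model, for which they then prove a least singular value estimate. We use no result of these two papers. We have not found the decoupling inequality, Theorem~\ref{thm:decoupling}, in the literature.
\end{remark}

\begin{remark}
We do not reprove the separate local law \cite[Theorem 1.7]{HZ}. Our argument averages over complex phases, so, like \cite{HZ}, it does not treat Haar orthogonal matrices.
\end{remark}

\section{Preliminaries}

\subsection{Two classical results}
The only input from free probability is asymptotic freeness, which is also the starting point of \cite{HZ}.

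\begin{theorem}[\cite{Voi}; see {\cite[Sections 4.3 and 4.4]{HP}}]\label{thm:free}
Under assumptions \textup{(1)--(4)}, for every polynomial $p$ in two noncommuting variables,
$\tr[p(Y,Y^*)]\to\tau[p(y,y^*)]$ in probability.
\end{theorem}

Write $s_1(P)\geq\dots\geq s_N(P)$ for the singular values of a matrix $P$. Weyl's inequality \cite[Theorem 3.3.16]{HJ} states that
\begin{equation}\label{eq:weyl}
s_{i+j-1}(P+Q)\leq s_i(P)+s_j(Q),\qquad i+j-1\leq N.
\end{equation}

\subsection{A corner of a Haar unitary matrix}
The following estimate is standard, and we include its proof.

\begin{lemma}\label{lem:corner}
The upper left $k\times k$ block $U_{11}$ of $U$ satisfies
\[
\E\log|\det U_{11}|^2\geq-k\log\frac{5N}{k}.
\]
\end{lemma}

\begin{proof}
Let $G$ be an $N\times k$ matrix of independent standard complex Gaussians, and let $G_1$ be its top $k\times k$ block. By unitary invariance, the first $k$ columns of $U$ are distributed as $G(G^*G)^{-1/2}$. Hence $|\det U_{11}|^2$ is distributed as $|\det G_1|^2/\det(G^*G)$. Hadamard's inequality and concavity of the logarithm give $\E\log\det(G^*G)\leq k\log N$.

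By Gram--Schmidt, $|\det G_1|^2$ is distributed as $\Gamma_1\cdots\Gamma_k$, where $\Gamma_j$ is a sum of $j$ independent exponential variables of mean one. The logarithm of such an exponential variable has mean $-\gamma$, where $\gamma$ is Euler's constant, so $\E\log(\Gamma_j/j)\geq-\gamma$ by concavity. Thus
\[
\E\log|\det G_1|^2\geq\log k!-\gamma k\geq k\log k-(1+\gamma)k,
\]
and the lemma follows because $e^{1+\gamma}<5$.
\end{proof}

\section{Log-determinant estimate}\label{sect:logdet}

For deterministic matrices $P$ and $Q$, define
\[
\Phi(P,Q)=\E\log|\det(UPV^*+Q)|.
\]
All random log-determinants in this section are bounded above, so their expectations exist in $[-\infty,\infty)$ and may be computed by iterated integration. We have $\Phi(P,Q)=\Phi(Q,P)$, because $|\det(UPV^*+Q)|=|\det(P+U^*QV)|$. By invariance of Haar measure, $\Phi$ depends only on the singular values of $P$ and of $Q$. The first lemma shows that it is nondecreasing in each of them.

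\begin{lemma}\label{lem:monotone}
If $s_i(P')\leq c_i\,s_i(P)$ with $c_i\geq1$ for $i=1,\dots,N$, then
\[
\Phi(P',Q)\leq\Phi(P,Q)+\sum_{i=1}^N\log c_i.
\]
\end{lemma}

\begin{proof}
We may take $P=\diag(p_1,\dots,p_N)$ with $p_j=s_j(P)$, and similarly for $P'$. Then $UPV^*=\sum_jp_ju_jv_j^*$, where $u_j$ and $v_j$ are the columns of $U$ and $V$. Since $u_iv_i^*$ has rank one, $\det(UPV^*+Q)=\alpha+\beta p_i$ with $\alpha$ and $\beta$ not depending on $p_i$. Replacing $u_i$ by $e^{\mathrm i\theta}u_i$ preserves the law of $U$ and turns this determinant into $\alpha+\beta p_ie^{\mathrm i\theta}$. By Jensen's formula,
\[
\Phi(P,Q)=\E\int_0^{2\pi}\log|\alpha+\beta p_ie^{\mathrm i\theta}|\,\frac{d\theta}{2\pi}
=\E\log\max\{|\alpha|,|\beta|p_i\}.
\]
Replacing $p_i$ by any number in $[0,c_ip_i]$ raises the right-hand side by at most $\log c_i$. Now change the diagonal entries one at a time.
\end{proof}

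\begin{lemma}\label{lem:lower}
For $1\leq k<N$,
\[
\Phi(P,Q)\geq\sum_{i=1}^k\log s_i(P)+\sum_{i=1}^{N-k}\log s_i(Q)-k\log\frac{5N}{k}.
\]
\end{lemma}

\begin{proof}
Let $P_1=\diag(s_1(P),\dots,s_k(P))$ and $Q_1=\diag(s_1(Q),\dots,s_{N-k}(Q))$. Applying Lemma~\ref{lem:monotone} with all $c_i=1$ to each argument of $\Phi$, we get $\Phi(P,Q)\geq\Phi(P_1\oplus0,\,0\oplus Q_1)$. In blocks of sizes $k$ and $N-k$,
\[
U(P_1\oplus0)V^*+(0\oplus Q_1)=
\begin{pmatrix}U_{11}&0\\U_{21}&I\end{pmatrix}
\begin{pmatrix}P_1&0\\0&Q_1\end{pmatrix}
\begin{pmatrix}V_{11}&0\\V_{21}&I\end{pmatrix}^{*}.
\]
The determinant has modulus $|\det U_{11}|\,|\det V_{11}|\det P_1\det Q_1$. Take logarithms and apply Lemma~\ref{lem:corner} to $U$ and to $V$.
\end{proof}

Reordering the entries of $\Sigma$ does not change the law of $Y$, so from now on we write $\Sigma=\diag(\sigma_1,\dots,\sigma_N)$ with $\sigma_1\geq\dots\geq\sigma_N$. Given $1\leq k<N$, let
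\begin{equation}\label{eq:Sigma0}
\Sigma_0=\diag(0,\dots,0,\sigma_{k+1},\dots,\sigma_N).
\end{equation}
The main result of this section bounds the expected log-determinant from below by a sum that omits the $k$ smallest singular values.

\begin{theorem}[Decoupling inequality]\label{thm:decoupling}
Let $1\leq k<N$ and $\sigma_k>0$. For every deterministic matrix $B$,
\[
\E\log|\det(U\Sigma V^*+B)|\geq\E\sum_{i=1}^{N-k}\log s_i(U\Sigma_0V^*+B)-k\log\frac{10N}{k\sigma_k}.
\]
\end{theorem}

\begin{proof}
Let $(U',V')$ be an independent copy of $(U,V)$, and set
\[
X_0=U\Sigma_0V^*,\qquad X_1=U'(\Sigma-\Sigma_0)V'^*,\qquad S=X_0+X_1.
\]
We estimate $\E\log|\det(S+B)|$ from both sides. By \eqref{eq:weyl},
\begin{align*}
s_i(S)&\leq s_i(X_1)+s_1(X_0)=\sigma_i+\sigma_{k+1}\leq2\sigma_i&&\text{for }i\leq k,\\
s_i(S)&\leq s_{k+1}(X_1)+s_{i-k}(X_0)=\sigma_i&&\text{for }i>k.
\end{align*}
The law of $S$ is invariant under left and right multiplication by unitary matrices, so it is unchanged when $S$ is multiplied on the two sides by new independent Haar unitary matrices. Together with Lemma~\ref{lem:monotone}, this gives
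\[
\E\log|\det(S+B)|=\E\,\Phi(S,B)\leq\Phi(\Sigma,B)+k\log2.
\]
On the other hand, conditioning on $X_0$ and using Lemma~\ref{lem:lower} gives
\begin{align*}
\E\log|\det(S+B)|&=\E\,\Phi(\Sigma-\Sigma_0,\,X_0+B)\\
&\geq k\log\sigma_k+\E\sum_{i=1}^{N-k}\log s_i(X_0+B)-k\log\frac{5N}{k}.
\end{align*}
The theorem follows by comparing the two bounds.
\end{proof}

\section{The deformed single ring theorem}\label{sect:main}

We now prove Theorem~\ref{thm:main}. Multiplying $A$, $\Sigma$, $a$ and $T$ by a common positive constant, we may assume that $M=1/5$. Since $\tau$ is faithful, the bounds on the moments give $\|a\|,\|T\|\leq1/5$ as well. Let
\[
D=\{\lambda\in\C:|\lambda|<1/2\}.
\]
Then $\mu_Y$ and $\mu_y$ are supported in $\{|z|\leq2/5\}\subset D$, and $Y-\lambda$ and $y-\lambda$ are contractions for $\lambda\in D$. For a matrix $Z$ with $\|Z\|\leq1$, put $\ell_i(Z)=-\log s_i(Z)$, so that
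\[
0\leq\ell_1(Z)\leq\dots\leq\ell_N(Z)\leq\infty.
\]
We need one lemma, which bounds the total contribution of the singular values below $e^{-L}$. We write $t_+=\max\{t,0\}$.

\begin{lemma}\label{lem:UI}
If $1\leq k<N$, $\sigma_k>0$ and $L>0$, then
\[
\E\int_D\frac1N\sum_{i=1}^N\bigl(\ell_i(Y-\lambda)-L\bigr)_+\,d^2\lambda
\leq\frac{N}{kL}+\frac kN\log\frac{10N}{k\sigma_k}.
\]
\end{lemma}

\begin{proof}
Let $Y_0=U\Sigma_0V^*+A$, with $\Sigma_0$ as in \eqref{eq:Sigma0}; note that $\|Y_0\|\leq2/5$. Fix $\lambda\in D$, and write $Z=Y-\lambda$, $Z_0=Y_0-\lambda$ and $\rho=k\log\frac{10N}{k\sigma_k}>0$. Theorem~\ref{thm:decoupling} with $B=A-\lambda$ reads
\begin{equation}\label{eq:full}
\E\sum_{i=1}^N\ell_i(Z)\leq\E\sum_{i=1}^{N-k}\ell_i(Z_0)+\rho.
\end{equation}
Since $Z-Z_0$ has rank $k$, \eqref{eq:weyl} gives $\ell_{i+k}(Z)\geq\ell_i(Z_0)$ for $i\leq N-k$. As all the $\ell_i$ are nonnegative,
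\begin{equation}\label{eq:truncated}
\E\sum_{i=1}^N\min\{\ell_i(Z),L\}\geq\E\sum_{i=1}^{N-k}\min\{\ell_i(Z_0),L\}.
\end{equation}
Both sides of \eqref{eq:truncated} are finite. Subtracting it from \eqref{eq:full}, we obtain
\begin{equation}\label{eq:tails}
\E\sum_{i=1}^N(\ell_i(Z)-L)_+\leq\E\sum_{i=1}^{N-k}(\ell_i(Z_0)-L)_++\rho.
\end{equation}

The sum on the right omits the $k$ largest terms, so it has a deterministic bound. Indeed, $\sum_{j=1}^N\ell_j(Z_0)=N|h_{Y_0}(\lambda)|$, and therefore $\ell_i(Z_0)\leq\frac Nk|h_{Y_0}(\lambda)|$ for $i\leq N-k$. Since $(t-L)_+\leq t^2/(4L)$,
\begin{equation}\label{eq:square}
\frac1N\sum_{i=1}^{N-k}(\ell_i(Z_0)-L)_+\leq\frac1{4LN}\sum_{i=1}^{N-k}\ell_i(Z_0)^2\leq\frac{N}{4kL}\,h_{Y_0}(\lambda)^2.
\end{equation}
The eigenvalues $z_j$ of $Y_0$ lie in $D$. By \eqref{eq:matrixpotential} and the Cauchy--Schwarz inequality,
\[
\int_Dh_{Y_0}(\lambda)^2\,d^2\lambda\leq\frac1N\sum_{j=1}^N\int_D\log^2|z_j-\lambda|\,d^2\lambda\leq\int_{|w|<1}\log^2|w|\,d^2w=\frac\pi2.
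\]
Divide \eqref{eq:tails} by $N$, insert \eqref{eq:square}, and integrate over $D$, which has area $\pi/4$. The resulting bound is $\frac\pi8\cdot\frac N{kL}+\frac\pi4\cdot\frac\rho N$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $L>0$, let $g_L(t)=\max\{\log t,-L\}$, a continuous function from $[0,1]$ to $[-L,0]$. For $\lambda\in D$, put
\[
h_Y^L(\lambda)=\tr[g_L(|Y-\lambda|)],\qquad h_y^L(\lambda)=\tau[g_L(|y-\lambda|)].
\]
Then
\begin{equation}\label{eq:three}
|h_Y-h_y|\leq(h_Y^L-h_Y)+|h_Y^L-h_y^L|+(h_y^L-h_y)
\end{equation}
almost everywhere on $D$.

The first term on the right is the integrand of Lemma~\ref{lem:UI}. Because $\mu_\sigma\neq\delta_0$, there is a $\delta>0$ with $\mu_\sigma((\delta,\infty))>0$. Fix $0<\varepsilon<\mu_\sigma((\delta,\infty))$ and take $k=\lfloor\varepsilon N\rfloor$. By weak convergence, $\sigma_k>\delta$ for all large $N$.

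For the second term, approximate $t\mapsto g_L(\sqrt t)$ uniformly on $[0,1]$ by polynomials. Theorem~\ref{thm:free} then shows that $h_Y^L(\lambda)\to h_y^L(\lambda)$ in probability for each $\lambda\in D$. Both lie in $[-L,0]$, so $\E\int_D|h_Y^L-h_y^L|\,d^2\lambda\to0$ by bounded convergence.

Integrating \eqref{eq:three}, we conclude that
\[
\limsup_{N\to\infty}\E\int_D|h_Y-h_y|\,d^2\lambda\leq\frac1{\varepsilon L}+\varepsilon\log\frac{10}{\varepsilon\delta}+\int_D(h_y^L-h_y)\,d^2\lambda.
\]
As $L\to\infty$, the last integral tends to $0$, since $h_y^L\downarrow h_y$ and $h_y\in L^1(D)$. Letting $L\to\infty$ and then $\varepsilon\to0$ shows that the left-hand side is $0$. Hence, for every $f\in C_c^\infty(D)$,
\[
\E\left|\int f\,d\mu_Y-\int f\,d\mu_y\right|\leq\frac{\|\Delta f\|_\infty}{2\pi}\,\E\int_D|h_Y-h_y|\,d^2\lambda\longrightarrow0.
\]
Every continuous function can be approximated by such $f$ uniformly on $\{|z|\leq2/5\}$, where all the measures are supported. This completes the proof.
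\end{proof}

\section{Example: a Jordan block with singular noise}

Let $A$ be the nilpotent $N\times N$ Jordan block. It differs from a cyclic permutation matrix in one entry, so its limit $a$ in $\ast$-distribution is a Haar unitary, and $\mu_a$ is uniform on the unit circle. For $\Sigma=0$ we have $\mu_Y=\delta_0$ for every $N$. Thus the condition $\mu_\sigma\neq\delta_0$ cannot be deleted from Theorem~\ref{thm:main}.

Now fix $c>0$ and $0<p<1$, both as small as we like, and let $\Sigma$ be $c$ times a diagonal projection of rank $\lfloor pN\rfloor$. Theorem~\ref{thm:main} gives $\mu_Y\to\mu_{T+a}$ in probability. Here $A$ is not normal and $\Sigma$ is not invertible, so the theorems of \cite{HZ} do not apply. The Jordan block is treated in \cite[Section 6]{HZ} under the hypothesis $\|\Sigma^{-1}\|\leq N^\alpha$.

\end{document}
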